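\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\C{\mathbb C}\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\F{\mathbb F}
\def\A{\mathbb A}\def\LL{\mathbb L}\def\Gm{\mathbb G_m}
\def\vv{{\bf v}}\def\ww{{\bf w}}
\def\cO{\mathcal O}\def\cX{\mathcal X}\def\cY{\mathcal Y}\def\cZ{\mathcal Z}
\def\GL{{\rm GL}}\def\PGL{{\rm PGL}}\def\Rep{{\rm Rep}}
\def\Br{{\rm Br}}\def\Brnr{{\rm Br}_{\rm nr}}
\def\Var{{\rm Var}}\def\St{{\rm St}}
\newcommand{\pr}[1]{\langle #1\rangle}

\begin{document}

\title{Kac's cell conjecture fails for every wild quiver}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
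Kac conjectured in 1982 that the isomorphism classes of indecomposable representations of a quiver with a given dimension vector can be cut into affine spaces, counted by the coefficients of the Kac polynomial. We show that this is false for every wild quiver. The obstruction is $2$-torsion in cohomology, which point counts do not detect. It comes from the classifying stack of $\PGL_8$: we prove that its class in the Grothendieck ring of complex stacks is not the inverse of the class of $\PGL_8$.
\end{abstract}

\section{The main results}

Fix a finite quiver $\Gamma=(I,\Omega)$ with vertices $I=\{1,\dots,r\}$; loops and multiple arrows are allowed. For a non-zero $\vv\in\Z_{\ge0}^r$, the Kac polynomial $A_\vv(q)=\sum_i a_iq^i$ counts the absolutely indecomposable $\F_q$-representations of dimension $\vv$ up to isomorphism.

All varieties and stacks below are over $\C$. Put $\GL_\vv=\prod_i\GL_{v_i}$ and $G_\vv=\GL_\vv/\Gm$. The indecomposable representations form a constructible $G_\vv$-stable subset of the representation space $\Rep(\Gamma,\vv)$. By Rosenlicht's theorem it is a finite disjoint union of invariant locally closed subvarieties which have geometric quotients. Let $X_\vv$ be the disjoint union of these quotients. Its points are the isomorphism classes of indecomposables, and it is well defined up to piecewise isomorphism. In particular it has a well-defined class $\{X_\vv\}$ in the Grothendieck ring of varieties $K_0(\Var)$. We write $\LL=\{\A^1\}$.

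The first two conjectures of Kac \cite{kac} say that, for a quiver without loops, $a_0$ is a root multiplicity, and that all $a_i$ are non-negative. Crawley-Boevey and Van den Bergh \cite{cbvdb} proved both for indivisible $\vv$. In general the first was proved by Hausel \cite{hausel} and the second by Hausel, Letellier and Rodriguez-Villegas \cite{hlrv}. Kac's third conjecture proposed a geometric reason for this positivity.

\begin{conjecture}[{\cite[Conjecture 3]{kac}}]\label{cells}
The variety $X_\vv$ is piecewise isomorphic to a disjoint union of affine spaces, with $a_i$ copies of $\A^i$.
\end{conjecture}

This is the weakest form of the statement. Kac asks for locally closed cells, and Kinser and Weist \cite{kw} study cells which lift to families of normal forms; either would imply Conjecture~\ref{cells}. It holds for Dynkin and extended Dynkin quivers by the classification of their representations, and further cases are established in \cite{kw}. For the quiver with one vertex and several loops it would imply that the fields of matrix invariants are rational, a classical problem surveyed in \cite{lebruyn}.

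Let $\gamma(\vv)=\sum_iv_i^2-\sum_{i\to j\in\Omega}v_iv_j$, let $(\vv,\ww)=\gamma(\vv+\ww)-\gamma(\vv)-\gamma(\ww)$, and let ${\bf e}_i$ be the coordinate vectors. A connected quiver is \emph{wild} if $\gamma$ takes a negative value, that is, if it is neither Dynkin nor extended Dynkin.

\begin{theorem}\label{main}
Let $\Gamma$ be connected.

(i) Conjecture~\ref{cells} holds for all dimension vectors if and only if $\Gamma$ is not wild.

(ii) If $\Gamma$ is wild and $r\ge2$, there is an $N$ such that $\{X_\vv\}\notin\Z[\LL]$ whenever $\gcd(\vv)=8$ and $v_i\ge N$, $(\vv,{\bf e}_i)\le-N$ for all $i$. There are infinitely many such $\vv$.

(iii) Let $\Gamma$ have one vertex and $g\ge2$ loops. For every sufficiently large prime $m$, at least one of $\{X_m\}$ and $\{X_{8m}\}$ is not in $\Z[\LL]$. If $g\ge300$ then $\{X_8\}\notin\Z[\LL]$.
\end{theorem}

We deduce this from a result on classifying stacks. Let
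$$
K_0(\St)=K_0(\Var)\big[\LL^{-1},(\LL^n-1)^{-1}:n\ge1\big]
$$
be the Grothendieck ring of stacks of finite type with affine stabilizers \cite{ek1}. For a connected linear group $G$, Lang's theorem suggests the formula $\{BG\}=\{G\}^{-1}$. The question whether it holds goes back to Behrend--Dhillon \cite{bd} and Ekedahl \cite{ek1}. It holds for special groups, for $\PGL_2$ and $\PGL_3$ \cite{bergh}, for ${\rm SO}_n$ \cite{dy,tv}, and for $G_2$, ${\rm Spin}_7$ and ${\rm Spin}_8$ \cite{pt}. Scavia \cite{scavia} showed that it can fail for non-split tori over non-closed fields. We know of no earlier connected counterexample over an algebraically closed field.

For every field $F$ there is a ring homomorphism $P_F:K_0(\Var)\to\Z[u]$ with
$$
P_F(Y)=\sum_i\dim H^i(Y;F)\,u^i\qquad\text{for $Y$ smooth and projective;}
$$
see \cite{gs,bittner}. It sends $\LL$ to $u^2$ and so extends to $P_F:K_0(\St)\to\Q(u)$. Our main technical result is the following.

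\begin{theorem}\label{pgl}
The rational function $P_{\F_2}(B\PGL_8)$ has a pole at a point $u$ such that $u^2$ is a root of unity of order $14$, $28$ or $56$. In particular
$$
\{B\PGL_8\}\cdot\{\PGL_8\}\ne1\qquad\text{in }K_0(\St).
$$
\end{theorem}

Here is the idea of the proof. Let $T\subset\PGL_8$ be the diagonal torus. The Jordan normal form expresses $\{B\PGL_8\}$ through smaller groups, and only $T\rtimes S_8$ can produce such a pole. We split its contribution according to the subgroups of $S_8$. All of them turn out to be harmless except the group of affine transformations of $\F_8$, of order $56$. Its contribution is non-zero because of an unramified Brauer class found by Saltman \cite{saltman}, and its numerator has too small a degree to cancel its denominator.

\begin{remark}
1. Detecting classes of stacks by torsion in cohomology, and in particular by the unramified Brauer group, is an idea of Ekedahl \cite{ek1,ek2}, who used it to find finite groups with $\{BG\}\neq1$. Burnside rings were used to compute classes of tori and of their classifying stacks by R\"okaeus \cite{rokaeus}, Bergh \cite{bergh} and Scavia \cite{scavia}. The unramified Brauer group of $B\PGL_n$ itself is zero (Saltman; see \cite{cts}), which is why we study poles instead of leading coefficients.

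2. The proof of positivity in \cite{hlrv} attaches legs to $\Gamma$, which makes the dimension vector indivisible, and then takes an isotypical part of cohomology with complex coefficients. Theorem~\ref{main} shows that the resulting numbers $a_i$ are not in general numbers of cells of $X_\vv$.

3. Our obstruction vanishes for indivisible $\vv$, and we do not settle Conjecture~\ref{cells} in that case. Nor do we decide whether the field of invariants of $8\times8$ matrices is rational.
\end{remark}

\section{Proof of Theorem \ref{pgl}}

\subsection{Poincar\'e polynomials modulo $2$}\label{measure}

We use the following standard properties of $K_0(\St)$; see \cite[\S1]{ek1} and \cite[\S3]{bridgeland}.
\begin{itemize}
\item A $\GL_n$-torsor over $\cY$ has class $\{\GL_n\}\{\cY\}$. A torsor under a vector bundle of rank $n$ has class $\LL^n\{\cY\}$. Hence, if $U$ is unipotent and acts trivially on $Y$, then $\{[Y/(U\rtimes G)]\}=\LL^{-\dim U}\{[Y/G]\}$.
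\item A representable morphism which is an equivalence on groupoids of $\C$-points preserves classes.
\item Every stack is stratified by quotients $[Y/\GL_n]$. Hence $\deg P_F(\cY)\le2\dim\cY$, where the degree of a rational function is the order of its pole at infinity.
\end{itemize}
Put
$$
P:=P_{\F_2},\qquad\tau:=P_{\F_2}-P_\Q .
$$
The map $\tau$ is additive, satisfies $\tau(\LL x)=u^2\tau(x)$, and vanishes on $\Z[\LL]$. We write $\Brnr(X)$ for the unramified Brauer group of the function field of an irreducible variety $X$. It is a stable birational invariant; for this and its other basic properties see \cite{cts}.

\begin{lemma}\label{lead}
If $X$ is irreducible and unirational of dimension $n$, then
$$
\tau(X)=\big(\dim_{\F_2}\Brnr(X)[2]\big)\,u^{2n-2}+\text{terms of lower degree.}
$$
\end{lemma}

\begin{proof}
Let $Y$ be a smooth projective model of $X$. The difference $\{X\}-\{Y\}$ is a combination of smooth projective varieties of dimension at most $n-1$. Their top Betti numbers do not depend on the coefficients, so $\deg(\tau(X)-\tau(Y))\le2n-3$.

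Let $t_i=\dim H^i(Y;\Z)[2]$. By Poincar\'e duality and universal coefficients, the coefficient of $u^{2n-i}$ in $\tau(Y)$ is $t_i+t_{i+1}$. As $Y$ is unirational it is simply connected, so $t_0=t_1=t_2=0$, and $H^3(Y;\Z)_{\rm tors}=\Br(Y)=\Brnr(X)$ \cite{am}.
\end{proof}

\begin{lemma}\label{transfer}
Let a finite group $K$ act freely on a smooth irreducible quasi-projective variety $Y$. For a finite $K$-set $E$ put $Y_E=(E\times Y)/K$. Let $F=\Q$ or $\F_2$. If the $K$-modules $F[E]$ and $F[E']$ are isomorphic, then $P_F(Y_E)=P_F(Y_{E'})$.
\end{lemma}

\begin{proof}
We use Voevodsky's geometric motives with integer coefficients \cite[\S4]{voevodsky}. The motive $M(X)$ of a smooth variety is functorial for finite correspondences. The motive with compact support $M^c(X)$ has localization triangles, and it equals $M(X)^*(n)[2n]$ when $X$ is smooth of dimension $n$. Bondarko \cite[\S6]{bondarko} constructs an exact functor $t$ from geometric motives to the homotopy category of bounded complexes of Chow motives, which places the motive of a smooth projective variety in degree $0$. It follows that
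\begin{equation}\label{wc}
P_F(X)=\sum_{i,j}(-1)^j\dim H_i\big(t^jM^c(X);F\big)\,u^i ,
\end{equation}
because both sides are additive in $X$ and agree on smooth projective varieties.

The $K$-orbits in $E\times E'$ give a basis of the equivariant maps between the two permutation modules, over any ring. So there are equivariant maps $f:\Z[E]\to\Z[E']$ and $f':\Z[E']\to\Z[E]$ whose composites are both multiplication by an integer $a$ that is invertible in $F$. Indeed, lift or rescale an isomorphism over $F$ to get $f$, and let $f'$ be its adjugate.

An orbit $O\subset E\times E'$ defines the finite \'etale correspondence $Y_E\leftarrow Y_O\to Y_{E'}$, and these correspondences compose like the associated matrices. Thus $f$ and $f'$ induce maps between $M(Y_E)$ and $M(Y_{E'})$, and dually between $M^c(Y_E)$ and $M^c(Y_{E'})$, with composites equal to $a$. The complexes of $F$-vector spaces in \eqref{wc} for $Y_E$ and $Y_{E'}$ are therefore homotopy equivalent.
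\end{proof}

\subsection{Finite group actions}

Let $K$ be a finite group. By a \emph{$K$-stack} we mean a stack $\cY=[Y/G]$, where a linear group $G\rtimes K$ acts on a variety $Y$. For $K'\le K$ we put $[\cY/K']=[Y/(G\rtimes K')]$. Let $\mu$ be the M\"obius function of the lattice of subgroups, and define
$$
\pr\cY_K:=\sum_{K'\le K}|K'|\,\mu(K',K)\,\{[\cY/K']\}\in K_0(\St).
$$
This is additive under invariant stratifications, and it is multiplied by $\LL^n$ on passing to an equivariant vector bundle of rank $n$. M\"obius inversion gives
\begin{equation}\label{inversion}
|K|\,\{[\cY/K]\}=\sum_{K'\le K}\pr\cY_{K'} .
\end{equation}
A group is \emph{$2$-hypoelementary} if it has a normal $2$-subgroup with cyclic quotient.

\begin{lemma}\label{prim}
(i) If $\cY$ maps equivariantly to a finite $K$-set without fixed points, then $\pr\cY_K=0$.

(ii) Let $E$ be a finite $K$-set and $\cZ\to\cY$ a $K$-equivariant torsor under $\Gm^E$. Then
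$$
\pr\cZ_K=\prod_{O\in E/K}(\LL^{|O|}-1)\cdot\pr\cY_K .
$$

(iii) Let $K$ act freely on a smooth irreducible quasi-projective variety $Y$. Then $P_\Q\pr Y_K=0$ unless $K$ is cyclic, and $P\pr Y_K=0$ unless $K$ is $2$-hypoelementary.
\end{lemma}

\begin{proof}
Consider the virtual $K$-set
$$
\sum_{K'\le K}|K'|\,\mu(K',K)\,[K/K']=E_+-E_- ,
$$
which is a multiple of a primitive idempotent of the rational Burnside ring \cite{gluck}. By definition $\pr\cY_K=\{[(E_+\times\cY)/K]\}-\{[(E_-\times\cY)/K]\}$. For a proper subgroup $K_1$ we have
$$
|E_+^{K_1}|-|E_-^{K_1}|=\sum_{k\in K}\ \sum_{K'\supseteq k^{-1}K_1k}\mu(K',K)=0 .
$$
So $E_+$ and $E_-$ become isomorphic on restriction to any proper subgroup.

(i) We may assume that $\cY$ maps to $K/K_1$ with $K_1\ne K$, with fibre $\cY_1$. Then $[(E_\pm\times\cY)/K]=[(E_\pm\times\cY_1)/K_1]$, and these two stacks are isomorphic.

(ii) Treating one orbit at a time, we may assume that $E$ is transitive. Stratify the associated vector bundle with fibre $\A^E$ by the number $j$ of non-zero coordinates. The strata $j=0$ and $j=|E|$ are $\cY$ and $\cZ$. Every other stratum maps to the set of $j$-element subsets of $E$, and contributes zero by (i).

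(iii) If $K$ is not cyclic, then $\Q[E_+]$ and $\Q[E_-]$ have the same character. Conlon's theorem (\cite{conlon}, \cite[\S5.5]{benson}) says that two $K$-sets have isomorphic permutation modules over $\F_2$ if every $2$-hypoelementary subgroup has equally many fixed points on them. This applies to $E_\pm$ if $K$ is not $2$-hypoelementary. In both cases we conclude by Lemma~\ref{transfer}.
\end{proof}

Part (iii) is a geometric analogue of the class group relations of \cite{boltje}.

We fix some notation for the rest of this section. Let $\Phi_n$ denote the cyclotomic polynomials and put
$$
\Pi(u):=\Phi_{14}(u^2)\,\Phi_{28}(u^2)\,\Phi_{56}(u^2),\qquad\deg\Pi=2(6+12+24)=84 .
$$
Let $\cO\subset\Q(u)$ be the ring of fractions with denominator prime to $\Pi$. The element $u$ is a unit of $\cO$, and so is $u^{2a}-1$ whenever $14\nmid a$. We have to show that $P(B\PGL_8)\notin\cO$.

Let $T=\Gm^8/\Gm$, and let $Q=\Gm^{56}$ have coordinates indexed by the ordered pairs $i\ne j$. Embed $T$ in $Q$ by $t\mapsto(t_i/t_j)$ and put $T'=Q/T$, a torus of dimension $49$. Let $Z_8\subset\A^8$ be the set of points with distinct coordinates. The group $S_8$ acts on all of these, and it acts freely on $Z_8$.

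Suppose that $K\le S_8$ is $2$-transitive, and let $\cY$ be a $K$-stack. Then
\begin{equation}\label{twotrans}
\pr{\cY\times T'}_K=(\LL^{56}-1)\pr{\cY\times BT}_K,\qquad
\pr{\cY\times Z_8}_K=(\LL^8-\LL)\pr\cY_K .
\end{equation}
The first identity is Lemma~\ref{prim} (ii) for the $Q$-torsor $T'\to BT$. For the second, stratify $\A^8$ by the number of distinct coordinates. As $K$ fixes only the two trivial partitions of $\{1,\dots,8\}$, only $Z_8$ and the small diagonal contribute, by Lemma~\ref{prim} (i).

\subsection{The affine group of $\F_8$}

Label the eight coordinates by $\F_8$. Let $V\cong(\Z/2)^3$ be the group of translations, let $C=\F_8^\times$, and put $H=V\rtimes C$. This is a $2$-transitive subgroup of $S_8$ of order $56$. In this subsection we prove the following.

\begin{proposition}\label{pole}
We have $P\pr{BT}_H\notin\cO$.
\end{proposition}

The proper subgroups of $H$ are the subgroups of $V$ and the eight conjugates of $C$. Any two of the nine maximal subgroups meet trivially. Therefore
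\begin{equation}\label{mobH}
\pr Y_H=56\{[Y/H]\}-8\{[Y/V]\}-56\{[Y/C]\}+8\{Y\}.
\end{equation}
Let $R=\Gm^C$ be the torus of dimension $7$ whose coordinates are permuted regularly by $C$. As a $C$-module, $R[2]=\F_2[C]$ is the sum of the trivial module and the two irreducible modules of order $8$. In particular $V$ embeds equivariantly in $R$.

\begin{lemma}\label{isogeny}
If $A\subset R[2]$ is a $C$-stable subgroup of order $8$, then $R/A$ is $C$-equivariantly isomorphic to $R$.
\end{lemma}

\begin{proof}
For a suitable generator $c$ of $C$, the group $A$ is killed by $c^3-c-1$. Modulo $x^3-x-1$ we have $x^7-1\equiv2x^4$, and so $\Z[C]/(c^3-c-1)\cong\F_8$. Hence $c^3-c-1$ is an isogeny $R\to R$ of degree $8$, and its kernel is $A$.
\end{proof}

\begin{lemma}\label{coarse}
Let $K$ be either a finite abelian group or $H$, acting on a quasi-projective variety $Y$. Then the stack $[Y/K]$ and the variety $Y/K$ have the same class in $K_0(\St)$.
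\end{lemma}

\begin{proof}
Let $K$ be abelian. After stratifying we may assume that all points have the same stabilizer $K'$. Embed $K$ in a torus $D$. The variety $(Y\times D)/K$ is a $D$-torsor over $[Y/K]$ and a $D/K'$-torsor over $Y/K$. Since $D/K'\cong D$, the classes agree.

Now let $K=H$. The claim is clear on the free locus. A non-trivial proper subgroup of $V$ has normalizer $V$, and $C$ is its own normalizer. So the points whose stabilizer is conjugate to one of these groups form varieties induced from abelian subgroups, and the first case applies.

It remains to treat $Y=Y^V$, where $[Y/H]=[(Y\times BV)/C]$. The $C$-variety $Y\times(R/V)$ is an equivariant $R$-torsor over $Y\times BV$. By Lemma~\ref{isogeny} it is also an equivariant $R$-torsor over $Y$. Lemma~\ref{prim} (ii) gives $\pr{Y\times BV}_{K'}=\pr Y_{K'}$ for both subgroups $K'$ of $C$. By \eqref{inversion}, $\{[Y/H]\}=\{[Y/C]\}=\{Y/C\}=\{Y/H\}$.
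\end{proof}

The case $K=V$ of the next lemma is Saltman's example \cite{saltman}. We include a proof.

\begin{lemma}\label{brauer}
The group $\Brnr(T'/K)[2]$ is trivial for $K=1,C$, and has order $2$ for $K=V,H$.
\end{lemma}

\begin{proof}
Restriction and corestriction preserve unramified classes. As $|C|$ is odd, the groups for $K=C$ and $K=H$ are the $C$-invariants in those for $K=1$ and $K=V$. Since $T'$ is rational, it suffices to treat $K=V$.

Put $G=T\rtimes V\subset\PGL_8$. Then $T'/V=Q/G$, and $Q$ is open in a generically free representation of $G$, namely the matrices with zero diagonal. Let $Y$ be the set of $s$-tuples of $8\times8$ matrices which generate the matrix algebra, with $s$ large. The group $G$ acts freely on $Y$ by conjugation, and the complement of $Y$ has large codimension. By the no-name lemma, $T'/V$ is stably birational to the smooth variety $X=Y/G$. In low degrees $X$ has the cohomology of $BG$. The group $H^2(BG;\Z)={\rm Hom}(G,\Gm)$ is finite, so
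$$
\Brnr(X)\subset\Br(X)=H^3(BG;\Z)_{\rm tors}\subset\Br(\C(X)).
$$

We first show that $\Brnr(X)$ is cyclic. The variety $Y/V$ is rational because $V$ is abelian. Hence $\Brnr(X)$ lies in the kernel of $H^3(BG;\Z)\to H^3(BV;\Z)$. By the spectral sequence of the split fibration $BT\to BG\to BV$, this kernel embeds in $H^1(V,\widehat T)$. The character lattice $\widehat T$ is the augmentation ideal of $\Z[V]$, so $H^1(V,\widehat T)=\Z/8$.

Let $\beta\in\Br(X)$ be the class of the central extension $\widetilde G=\Gm^8\rtimes V$ of $G$. A multiple $j\beta$ vanishes only if some character of $\widetilde G$ restricts to $z\mapsto z^j$ on scalars. On $\Gm^8$ such a character is $V$-invariant, hence a power of the determinant, so $8\mid j$. In particular $4\beta\ne0$.

Finally we show that $4\beta$ is unramified. As $T$ lifts to $\GL_8$, the class $\beta$ is split by $k'=\C(Y/T)$, a Galois extension of $k=\C(X)$ with group $V$. Take a discrete valuation of $k$ trivial on $\C$ and extend it to $k'$. Let $\kappa\subset\kappa'$ be the residue fields and $e$ the ramification index. The inertia group is cyclic, so $e\le2$. Let $\partial\beta\in H^1(\kappa,\Q/\Z)$ be the residue. Since $\beta$ dies in $k'$, the character $e\,\partial\beta$ dies in $\kappa'$. It therefore factors through ${\rm Gal}(\kappa'/\kappa)$, which is a subquotient of $V$ and is killed by $2$. Thus $\partial(4\beta)=0$.

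So $\Brnr(X)$ is a non-trivial subgroup of $\Z/8$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pole}]
Put $\rho(u)=P\pr{T'}_H$. Lemma~\ref{prim} (iii) for $T'\times Z_8$, together with \eqref{twotrans}, gives $P_\Q\pr{T'}_H=0$. So by \eqref{mobH} and Lemma~\ref{coarse},
$$
\rho=56\,\tau(T'/H)-8\,\tau(T'/V)-56\,\tau(T'/C)+8\,\tau(T').
$$
These four varieties are unirational of dimension $49$. By Lemmas~\ref{lead} and~\ref{brauer},
\begin{equation}\label{48}
\rho(u)=48\,u^{96}+\text{terms of lower degree.}
\end{equation}

The subtorus $Q^V\subset Q$ consists of the families $(z_{i-j})_{i\neq j}$, so it is $C$-equivariantly isomorphic to $R$. Its intersection with $T$ is $T^V={\rm Hom}(V,\Gm)$, a $C$-stable subgroup of $R[2]$ of order $8$. By Lemma~\ref{isogeny}, the image $R'$ of $Q^V$ in $T'$ is $H$-equivariantly isomorphic to $\Gm^{H/V}$. Lemma~\ref{prim} (ii) gives
$$
\pr{T'}_H=(\LL^7-1)\pr{T'/R'}_H .
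$$
By Lemma~\ref{coarse}, $P\pr{T'/R'}_H$ is a polynomial. Thus $u^{14}-1$ divides $\rho$.

By \eqref{twotrans} we have $P\pr{BT}_H=\rho/(u^{112}-1)$, and $\Pi$ divides $u^{112}-1$. If this fraction were in $\cO$, then $\Pi$ would divide $\rho$. As $\Pi$ is prime to $u^{14}-1$, the polynomial $\rho$ would have a divisor of degree $84+14=98$. This contradicts \eqref{48}.
\end{proof}

\subsection{The class equation}

A \emph{block datum} consists of
\begin{itemize}
\item a finite set $J$ with positive integers $m_j,w_j$ for $j\in J$, such that $\sum_jw_jm_j=8$;
\item a finite group $W$ acting on $J$ and preserving the $m_j$ and $w_j$;
\item a quasi-projective variety $Z$ on which $W$ acts freely.
\end{itemize}
To it we attach
$$
L=\Big(\prod_{j\in J}\GL_{m_j}\Big)\Big/\Gm,\qquad\cX=[Z/(L\rtimes W)],
$$
where $W$ permutes the factors of $L$ and $L$ acts trivially on $Z$. We call the datum \emph{exceptional} if some $m_j$ equals $8$, or if $|J|=8$ and $W$ is $2$-transitive on $J$.

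\begin{lemma}\label{torus}
Suppose that all $m_j=1$, and let $K\le W$. Then $P\pr{Z\times BL}_K\in\cO$, unless $|J|=8$ and $K$ is $2$-transitive on $J$.
\end{lemma}

\begin{proof}
Suppose that $L$ embeds equivariantly in $\Gm^E$, where $E$ is a $K$-set with no orbit of size divisible by $14$. By Lemma~\ref{prim} (ii), $P\pr{Z\times BL}_K$ is a unit of $\cO$ times $P\pr{Z\times(\Gm^E/L)}_K$. The latter is a polynomial, because $K$ acts freely on $Z$. So it suffices to find such an $E$.

If the image of $K$ in the symmetric group of $J$ has order prime to $7$, take for $E$ the ordered pairs of distinct elements of $J$. Otherwise the image contains a $7$-cycle. The seven indices it moves have $w_j=1$, so $|J|=8$. If $K$ is transitive then it is $2$-transitive. If not, it fixes the eighth index $j_0$, and $L\cong\Gm^E$ for $E=J\setminus\{j_0\}$.
\end{proof}

\begin{lemma}\label{classeq}
Let $O\subset J$ be a $W$-orbit on which $m_j=m\ge2$. Then
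\begin{equation}\label{ce}
\big(\LL^{|O|m^2}-\LL^{|O|}\big)\{\cX\}=\sum\LL^{-a'}\{\cX'\},
\end{equation}
a finite sum over block data with $\dim L'<\dim L$, with integers $a'\ge0$.

If the given datum is not exceptional, then none of the data on the right is. For the datum $BPGL_8$, where $m=8$, $W=1$ and $Z$ is a point, the only exceptional term on the right is $\{[Z_8/(T\rtimes S_8)]\}$.
\end{lemma}

\begin{proof}
We stratify the vector bundle $\mathcal E=[(Z\times\mathfrak{gl}_m^{\,O})/(L\rtimes W)]$ over $\cX$ by Jordan type. A type is a finite set $B$, labelling the eigenvalues, with a map $\pi:B\to O$ and non-empty partitions $\lambda_b$ such that $\sum_{\pi(b)=j}|\lambda_b|=m$ for each $j\in O$. There are finitely many types up to isomorphism and the action of $W$.

Fix a type. Let $W'$ be the group of pairs $(w,\sigma)$, with $w\in W$ and $\sigma$ a permutation of $B$, such that $\pi\sigma=w\pi$ and $\lambda_{\sigma b}=\lambda_b$. Let $Z'\subset Z\times\A^B$ be the open set on which the coordinates $x_b$ are distinct within each fibre of $\pi$. Then $W'$ acts freely on $Z'$.

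To $(x_b)$ attach the family of Jordan matrices with eigenvalues $x_b$ and block sizes $\lambda_b$. Its centralizer in $L$ does not depend on $(x_b)$, and it has the form $U\rtimes L'$ with $U$ unipotent. The group $L'$ is attached to the index set
$$
J'=(J\setminus O)\ \sqcup\ \{(b,k):b\in B,\ k\text{ is a part of }\lambda_b\},
$$
where $m'_{(b,k)}$ is the multiplicity of $k$ in $\lambda_b$. Put $w'_{(b,k)}=kw_{\pi(b)}$, and keep the old numbers on $J\setminus O$. This defines a block datum. Permuting the generalized eigenspaces gives an embedding $(U\rtimes L')\rtimes W'\to L\rtimes W$, and hence a representable morphism
$$
[Z'/((U\rtimes L')\rtimes W')]\longrightarrow\mathcal E .
$$

An element of $L\rtimes W$ carrying one of these Jordan families to another must match their eigenvalues. It therefore determines an element of $W'$, from which it differs by an element of $U\rtimes L'$. So the disjoint union of these morphisms over all types is an equivalence on $\C$-points. The type of scalar matrices contributes $\LL^{|O|}\{\cX\}$. Every other type contributes $\LL^{-\dim U}\{\cX'\}$ with $\dim L'<\dim L$. This proves \eqref{ce}.

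Suppose that a datum on the right is exceptional. As $\dim L'<63$, we must have $|J'|=8$ with $W'$ $2$-transitive. The fibres of the surjection $J'\to J$ form a $W'$-invariant partition, and $|J|<8$. So $J$ is a single point. All $w'$ and $m'$ equal $1$, so $m=8$ and the type is the regular semisimple one. Both remaining claims follow.
\end{proof}

\begin{proposition}\label{harmless}
If a block datum is not exceptional, then $P(\cX)\in\cO$.
\end{proposition}

\begin{proof}
We use induction on $\dim L$. If all $m_j=1$, apply \eqref{inversion} and Lemma~\ref{torus}. Otherwise apply Lemma~\ref{classeq}. As $|O|m\le8$, the number $|O|(m^2-1)$ is one of
$$
3,\ 6,\ 9,\ 12,\ 8,\ 16,\ 15,\ 30,\ 24,\ 35,\ 48,\ 63 .
$$
None of these is divisible by $14$, so $P$ sends the factor on the left of \eqref{ce} to a unit of $\cO$.
\end{proof}

\subsection{Proof of Theorem \ref{pgl}}

By Lemma~\ref{classeq}, Proposition~\ref{harmless} and \eqref{inversion},
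\begin{equation}\label{final}
8!\,(u^{128}-u^2)\,P(B\PGL_8)\equiv\sum_{K\le S_8}P\pr{Z_8\times BT}_K\pmod\cO .
\end{equation}
By Lemma~\ref{torus} we may drop all $K$ which are not $2$-transitive. For $2$-transitive $K$, the term equals $P\pr{Z_8\times T'}_K/(u^{112}-1)$ by \eqref{twotrans}. By Lemma~\ref{prim} (iii) it vanishes unless $K$ is $2$-hypoelementary.

Let $K$ be $2$-transitive and $2$-hypoelementary. Being solvable and primitive, it is conjugate to $V\rtimes K_1$ for a subgroup $K_1\le\GL(V)$, which is transitive on $V\setminus\{0\}$. A normal $2$-subgroup of $K_1$ fixes a non-zero vector, hence fixes all of them, and is trivial. So $K_1$ is cyclic. It acts faithfully and transitively on seven points, so it has order $7$. By Sylow's theorem in $\GL(V)$, the group $K$ is conjugate to $H$.

Hence, by \eqref{twotrans}, the right side of \eqref{final} is congruent to a positive integer multiple of $(u^{16}-u^2)P\pr{BT}_H$. The factor $u^{16}-u^2$ is a unit of $\cO$. Proposition~\ref{pole} now gives $P(B\PGL_8)\notin\cO$.

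On the other hand $\{\PGL_8\}=\LL^{28}\prod_{j=2}^8(\LL^j-1)$, so $1/P(\PGL_8)\in\cO$. This proves the second assertion.\qed

\section{Indecomposable representations of wild quivers}

\subsection{Preliminaries}

We first express $\{BG_\vv\}$ through the classes $\{B\PGL_n\}$. Let $\mathcal K=K_0(\St)\otimes_{\Z[\LL]}\Q(\LL)$; the maps $P_F$ and $\tau$ extend to it. In this subsection we regard $\vv$ as a non-empty multiset of positive integers, discarding zero entries. For $d\ge1$ put
$$
f_d(\vv)=\prod_i\Big(\LL^{-v_i^2}\prod_{j=1}^{v_i/d}(1-\LL^{-jd^2})^{-1}\Big)
$$
if $d$ divides every $v_i$, and $f_d(\vv)=0$ otherwise. Thus $f_1(\vv)=\{\GL_\vv\}^{-1}$, and $f_d(\vv)$ is obtained from $f_1(\vv/d)$ by the substitution $\LL\mapsto\LL^{d^2}$.

\begin{lemma}\label{expand}
Let $b$ be a function on such multisets, with values in a $\Q(\LL)$-vector space. Suppose that
\begin{equation}\label{rank}
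\LL^{aa'}b(a,a',\ww)=\sum_{s=0}^{\min(a,a')}\LL^{-s(a+a'-2s)}\,b(s,a-s,a'-s,\ww)
\end{equation}
for all $a,a'\ge1$ and all $\ww$, possibly empty. Then there are unique vectors $c_d$ such that $b(\vv)=\sum_df_d(\vv)c_d$ for all $\vv$.
\end{lemma}

\begin{proof}
The function $f_1$ satisfies \eqref{rank}, as one sees by counting $a\times a'$ matrices over $\F_q$ by rank. So does $f_d$: if $d$ divides $a$, $a'$ and $\ww$ this follows by substitution, and otherwise every term is zero.

The matrix $(f_d(n))_{d,n\ge1}$ is triangular with non-zero diagonal. So there are unique $c_d$ for which the formula holds on one-element multisets. In \eqref{rank} the term $s=0$ is $b(a,a',\ww)$, and all other terms have a smaller sum of entries. The formula for all $\vv$ follows by induction on that sum.
\end{proof}

The function $b(\vv)=\{BG_\vv\}$ satisfies \eqref{rank}. To see this, stratify the representation ${\rm Hom}(\C^a,\C^{a'})$ of $G_{(a,a',\ww)}$ by rank. The maps of rank $s$ form one orbit, and the stabilizer is the semidirect product of $G_{(s,a-s,a'-s,\ww)}$ with a unipotent group of dimension $s(a+a'-2s)$. Hence there are elements $c_d\in\mathcal K$ such that
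\begin{equation}\label{cd}
\{BG_\vv\}=\sum_{d\mid\vv}c_d\,f_d(\vv),\qquad c_1=\LL-1 .
\end{equation}
The measure $P_\Q$ is multiplicative on torsors under connected groups \cite{dl}. So $P_\Q(B\PGL_n)=1/P_\Q(\PGL_n)$ for all $n$, which says that $P_\Q(c_d)=0$ for $d>1$. Put $\tau_d=\tau(c_d)$. Then $\tau_1=0$, and $\tau_d=P(c_d)$ for $d>1$. Theorem~\ref{pgl} shows that $\tau(B\PGL_8)\neq0$, and therefore
\begin{equation}\label{nonzero}
\tau_2,\ \tau_4,\ \tau_8\ \text{ are not all zero.}
\end{equation}

The next proposition is needed only for quivers with one vertex.

\begin{proposition}\label{mult}
If $m$ is an odd prime and $d\mid8$, then $(\LL-1)\,c_{dm}=c_d\,c_m$.
\end{proposition}

\begin{proof}
For a stack $\cY$, let $\mathcal K(\cY)$ be the Grothendieck ring of stacks over $\cY$, defined by the scissor and vector bundle relations and tensored with $\Q(\LL)$. These rings have pull-backs and push-forwards satisfying the projection formula. Write $\int_\cY$ for the push-forward to $\mathcal K$.

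Let $\chi$ be a $\Gm$-gerbe on $\cY$, and let $\mathcal B^\chi_a\to\cY$ be the stack of $\chi$-twisted vector bundles of rank $a$. Stratifying homomorphisms by rank shows, as above, that $\vv\mapsto\prod_i\{\mathcal B^\chi_{v_i}\}\in\mathcal K(\cY)$ satisfies \eqref{rank}. Let $\iota^\chi_d\in\mathcal K(\cY)$ be the coefficients given by Lemma~\ref{expand}. They commute with pull-back. Expanding $\{\mathcal B^\chi_a\}\{\mathcal B^\chi_{a'}\}$ in two ways and using triangularity shows that they are orthogonal idempotents. In particular
\begin{equation}\label{eigen}
\iota^\chi_d\,\{\mathcal B^\chi_a\}=f_d(a)\,\iota^\chi_d .
\end{equation}
One may think of $\iota_d^\chi$ as the locus where $\chi$ has index $d$.

\emph{Step 1. If $\cY$ carries a $\chi$-twisted bundle $\mathcal V$ of rank $n\ge1$, then $\sum_{d\mid n}\iota^\chi_d=1$.} We use induction on $n$. Put $\varepsilon=1-\sum_{d\mid n}\iota^\chi_d$. Over $\mathcal B_n^\chi$, stratify by rank the vector bundle of homomorphisms from $\mathcal V$ to the universal bundle. The stratum of rank $n$ is $\cY$, so
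$$
1=(\LL^{n^2}-1)\{\mathcal B^\chi_n\}-\sum_{0<s<n}\{\mathcal S_s\},
$$
where $\mathcal S_s$ is the stratum of rank $s$. We have $\varepsilon\{\mathcal B^\chi_n\}=0$. The stack $\mathcal S_s$ carries twisted bundles of ranks $s$ and $n-s$. By induction, the $\iota_d^\chi$ with $d\mid\gcd(s,n-s)$ add up to $1$ there, so $\varepsilon$ pulls back to zero. Hence $\varepsilon\{\mathcal S_s\}=0$, and $\varepsilon=0$.

\emph{Step 2. If $\chi=\chi_1\chi_2$ and $\iota^{\chi_1}_{d_1}\iota^{\chi_2}_{d_2}\iota^\chi_{d_3}\ne0$, then each of $d_1,d_2,d_3$ divides the product of the other two.} By \eqref{eigen} the product is a multiple of $\{\mathcal B^{\chi_1}_{d_1}\times_\cY\mathcal B^{\chi_2}_{d_2}\}\,\iota^\chi_{d_3}$. On this fibre product the tensor product of the universal bundles is $\chi$-twisted of rank $d_1d_2$. So $d_3\mid d_1d_2$ by Step 1. The other two cases are the same, using dual bundles.

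\emph{Step 3.} Let $D=\mu_{8m}=\mu_8\times\mu_m$, let $\chi_1,\chi_2$ be the two projections regarded as characters, and put $\chi=\chi_1\chi_2$. They map $D$ to the scalars of $\GL_8$, $\GL_m$ and $\GL_{8m}$ respectively. As $\GL_n/\mu_n\cong\PGL_n\times\Gm$, we have
\begin{align*}
\cY_1&:=B\big((\GL_8\times\GL_m)/D\big)=B\PGL_8\times B\PGL_m\times B\Gm^2,\\
\cY_2&:=B(\GL_{8m}/D)=B\PGL_{8m}\times B\Gm .
\end{align*}
A character of $D$ defines a gerbe on each of these stacks. Its twisted bundles are the representations on which $D$ acts by that character.

On both stacks there is a $\chi$-twisted bundle of rank $8m$. We claim that the greatest common divisor of the ranks of the $\chi_1$-twisted bundles is a power of $2$, and that for $\chi_2$ it is a power of $m$. This is clear on $\cY_1$. On $\cY_2$ put $E=\C^{8m}$. For $\chi_1$ use $E^{\otimes m^2}$ and $(\Lambda^mE)^{\otimes m}$, noting that $m\nmid\binom{8m}m$. For $\chi_2$ use $E^{\otimes8j}$ and $(\Lambda^8E)^{\otimes j}$ with $8j\equiv1\bmod m$, noting that $\binom{8m}8$ is odd. Steps 1 and 2 now give
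$$
\iota^\chi_{dm}=\iota^{\chi_1}_d\,\iota^{\chi_2}_m\qquad\text{on $\cY_1$ and on $\cY_2$.}
$$

For the standard gerbe on $B\PGL_n$ we have $\mathcal B_a=BG_{(n,a)}$. Comparing with \eqref{cd} gives $\int_{B\PGL_n}\iota_d=c_df_d(n)$. Now consider
$$
\cY=B\big((\GL_8\times\GL_m\times\GL_{8m})/D\big).
$$
Over $\cY_1$ it is $\mathcal B^\chi_{8m}$, and over $\cY_2$ it is the fibre product of $\mathcal B^{\chi_1}_8$ and $\mathcal B^{\chi_2}_m$. Computing $\int_\cY\iota^\chi_{dm}$ in these two ways by \eqref{eigen}, we get
$$
f_{dm}(8m)\,\frac{c_df_d(8)\,c_mf_m(m)}{(\LL-1)^2}=f_d(8)f_m(m)\,\frac{c_{dm}f_{dm}(8m)}{\LL-1}.
$$
This is the assertion.
\end{proof}

\subsection{The class of $X_\vv$}

Put $\delta_\vv=1-\gamma(\vv)=\dim\Rep(\Gamma,\vv)-\dim G_\vv$. For $N\ge0$, call $\vv$ \emph{$N$-deep} if $(\ww,\vv-\ww)\le-N$ for all dimension vectors $\ww\le\vv$ other than $0$ and $\vv$. The next two lemmas are quantitative forms of Kac's estimates for the fundamental region \cite{kac}.

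\begin{lemma}\label{deep}
Let $\Gamma$ be connected and $N\ge1$. If $v_i\ge N$ and $(\vv,{\bf e}_i)\le-N$ for all $i$, then $\vv$ is $N/2$-deep.
\end{lemma}

\begin{proof}
With $t_i=w_i/v_i$ we have the identity
$$
(\ww,\vv-\ww)=\sum_i(\vv,{\bf e}_i)\,v_it_i(1-t_i)-\sum_{i\to j\in\Omega}v_iv_j(t_i-t_j)^2 .
$$
Every summand makes a non-positive contribution. If $0<w_i<v_i$ for some $i$, then $v_it_i(1-t_i)\ge1/2$. Otherwise all $t_i$ are $0$ or $1$, and some arrow $i\to j$ has $t_i\ne t_j$.
\end{proof}

\begin{lemma}\label{approx}
If $\vv$ is $N$-deep, then
$$
\deg\Big(\tau(X_\vv)-u^{2\dim\Rep(\Gamma,\vv)}\,\tau(BG_\vv)\Big)\le2(\delta_\vv-N).
$$
\end{lemma}

\begin{proof}
If $\vv=\ww_1+\dots+\ww_s$ with $s\ge2$ non-zero terms, then
\begin{equation}\label{split}
\gamma(\vv)-\sum_k\gamma(\ww_k)=\tfrac12\sum_k(\ww_k,\vv-\ww_k)\le-N .
\end{equation}
Write $\Rep=\Rep(\Gamma,\vv)$, and choose the pieces defining $X_\vv$ so that $\dim{\rm End}$ is constant on each. The representations with ${\rm End}=\C$ have trivial stabilizer in $G_\vv$. They therefore make the same contribution to $\{X_\vv\}$ and to $\{[\Rep/G_\vv]\}=\LL^{\dim\Rep}\{BG_\vv\}$. It suffices to show that the rest of $X_\vv$ has dimension at most $\delta_\vv-N$, and that the rest of $\Rep$ has codimension at least $N$.

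Let $\mathcal N$ be the variety of pairs $(x,\theta)$ with $x\in\Rep$ and $\theta$ a non-zero nilpotent endomorphism of $x$. Fix the Jordan type of $\theta$, and let $\ww_k$ be the dimension vector of $\ker\theta^k/\ker\theta^{k-1}$. The linear maps intertwining $\theta_i$ and $\theta_j$ form a space of dimension $\sum_kw_{k,i}w_{k,j}$. So the corresponding stratum of $\mathcal N$ has dimension $\dim\GL_\vv-\sum_k\gamma(\ww_k)$. By \eqref{split}, $\dim\mathcal N\le\dim\Rep-N$.

Let $X'$ be a piece of $X_\vv$ on which $\dim{\rm End}=e\ge2$. Its orbits have dimension $\dim\GL_\vv-e$. The endomorphism algebras are local, so their nilpotent elements form spaces of dimension $e-1$. Hence $\dim X'+\dim\GL_\vv-1\le\dim\mathcal N$, which gives $\dim X'\le\delta_\vv-N$.

Finally, a representation with ${\rm End}\ne\C$ lies in the image of $\mathcal N$ or is decomposable. The direct sums of representations of dimensions $\ww$ and $\vv-\ww$ form a set of dimension at most $\dim\GL_\vv-\gamma(\ww)-\gamma(\vv-\ww)$. By \eqref{split} this is at most $\dim\Rep-N$.
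\end{proof}

\subsection{Proof of Theorem \ref{main}}

We expand rational functions in $\Q((u^{-1}))$ and take limits in the $u^{-1}$-adic topology. For $N$-deep $\vv$, Lemma~\ref{approx} and \eqref{cd} give
\begin{equation}\label{asym}
u^{2-2\delta_\vv}\,\tau(X_\vv)=\sum_{d\mid\vv}\tau_d\prod_{i=1}^r\prod_{j=1}^{v_i/d}(1-u^{-2jd^2})^{-1}+O(u^{2-2N}).
\end{equation}
Put
$$
\phi_d=\prod_{j\ge1}(1-u^{-2jd^2})^{-1},\qquad\Theta_r=\tau_2\phi_2^{\,r}+\tau_4\phi_4^{\,r}+\tau_8\phi_8^{\,r}.
$$
We claim that $\Theta_r\ne0$. It is the expansion of a meromorphic function on $|u|>1$. For $d<d'$ in $\{2,4,8\}$, the ratio $\phi_d/\phi_{d'}$ is a product of infinitely many factors $(1-u^{-a})^{-1}$. So it grows faster than every power of $(u-1)^{-1}$ as $u$ decreases to $1$. The $\tau_d$ are rational functions, not all zero by \eqref{nonzero}. Hence the first non-zero summand of $\Theta_r$ dominates the others, which proves the claim.

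\medskip
We now prove (ii). Take vectors $\vv$ with $\gcd(\vv)=8$ which satisfy the inequalities in (ii) with $N\to\infty$. By Lemma~\ref{deep}, the right side of \eqref{asym} tends to $\Theta_r$. So $\tau(X_\vv)\ne0$ once $N$ is large, and then $\{X_\vv\}\notin\Z[\LL]$.

Such vectors exist. Since $\Gamma$ is connected and wild, the Perron--Frobenius eigenvector $\bf p$ of the adjacency matrix of its underlying graph has $p_i>0$ and $({\bf p},{\bf e}_i)<0$ for all $i$. Since $r\ge2$, there are arbitrarily long primitive integer vectors with direction arbitrarily close to that of $\bf p$. Multiply them by $8$.

\medskip
Next we prove (iii). For the quiver with $g\ge2$ loops, the dimension $n$ is $2(g-1)(n-1)$-deep. Suppose that $\tau(X_m)=\tau(X_{8m})=0$ for infinitely many odd primes $m$, and let $m\to\infty$ among them. Formula \eqref{asym} for $\vv=m$ gives $\tau_m\to0$. By Proposition~\ref{mult},
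$$
\tau_{dm}=\frac{P(c_d)\,\tau_m}{u^2-1}\longrightarrow0\qquad\text{for }d\mid8 .
$$
So the right side of \eqref{asym} for $\vv=8m$ tends to $\Theta_1\ne0$, a contradiction.

For the explicit bound, embed $\PGL_8$ in $\GL_{63}$ by the adjoint representation. Then $\{B\PGL_8\}=\{\GL_{63}/\PGL_8\}/\{\GL_{63}\}$. The value of $\tau$ on the numerator is a non-zero polynomial, so
\begin{equation}\label{lower}
\deg\big(u^{128g}\,\tau(B\PGL_8)\big)\ge128g-2\cdot63^2=128g-7938 .
\end{equation}
For $\vv=8$ we have $\delta_\vv=64g-63$, and we may take $N=14(g-1)$. The error in Lemma~\ref{approx} then has degree at most $128g-126-28(g-1)$. For $g\ge300$ this is at most $128g-8498$. Hence $\tau(X_8)\ne0$.

\medskip
Finally we prove (i). For wild $\Gamma$ the conjecture fails by (ii) and (iii), since a union of affine spaces has class in $\Z[\LL]$. Otherwise we use the classification of indecomposables; see \cite{dr,kac}. The variety $X_\vv$ is empty if $\vv$ is not a root and is a point if $\vv$ is a real root. If $\vv$ is an imaginary root, it is piecewise isomorphic to the union of $\A^1$ and $r-1$ points, and $A_\vv(q)=q+r-1$.\qed

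\section{Examples}

{\it Example 1.} Let $\Gamma$ have two vertices and three arrows from the first to the second. For $\vv=(8k,8k+8)$ we have $\gcd(\vv)=8$, $(\vv,{\bf e}_1)=-8k-24$ and $(\vv,{\bf e}_2)=-8k+16$. So for all large $k$ the indecomposable triples of $(8k+8)\times8k$ matrices, up to equivalence, cannot be cut into affine spaces. They cannot be cut into products of affine spaces and tori either.

\bigskip
\noindent{\it Example 2.} Let $M_g$ be the smooth variety of simple $8$-dimensional modules over the free algebra on $g$ generators. Its number of $\F_q$-points is a polynomial in $q$ \cite{reineke}. The non-simple representations have codimension at least $7(g-1)$ in $\Rep$, so
$$
\deg\big(\tau(M_g)-u^{128g}\,\tau(B\PGL_8)\big)\le128g-126-14(g-1).
$$
By \eqref{lower}, $\{M_g\}\notin\Z[\LL]$ for $g\ge600$.

\bigskip
\noindent{\it Example 3.} Take the quiver with $g\ge300$ loops and $\vv=8$, and attach a leg as in \cite{hlrv}. The new dimension vector is $\tilde\vv=(8,7,\dots,1)$. Only $d=1$ occurs in \eqref{cd} for $\tilde\vv$, so $\tau(BG_{\tilde\vv})=0$. Attaching the leg therefore removes our obstruction. The complex cohomology of the generic quiver variety of $\tilde\vv$ determines $A_8(q)$ by \cite{hlrv}, but $\{X_8\}\ne A_8(\LL)$.

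\end{document}
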